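\documentclass[12pt]{article}

\usepackage{latexsym,amssymb,amsmath}
\usepackage[T1]{fontenc}
\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\fp}{\mathbb F_p}
\newcommand{\D}{\mathcal D}
\newcommand{\bt}{\beta^{(2)}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newenvironment{proof}{\noindent\textbf{Proof.}}{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}
\title{Largeness of deficiency 1 groups with first Betti number at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a finitely presented group is large if its first Betti number
is at least 3 and exceeds its second Betti number. Consequently a group of
deficiency 1 is large if and only if it has a finite index subgroup with
first Betti number at least 3. No separability, residual finiteness or
hyperbolicity is assumed, and the number 3 cannot be lowered. This answers
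a question of Button.
\end{abstract}

\section{Introduction}

A group is large if one of its finite index subgroups maps onto a
non-abelian free group. By a theorem of B.\,Baumslag and Pride \cite{bp},
this holds whenever the group has a finite presentation of deficiency at
least 2, that is, with at least two more generators than relators. In
deficiency 1 there are exceptions. A large group has finite index subgroups
with arbitrarily big first Betti number $\beta_1$, so it is natural to ask
how big $\beta_1$ must be in order to rule out the exceptions.

Button proved in \cite{but} Theorem 3.3 that a deficiency 1 group which is
LERF (subgroup separable) and has a finite index subgroup with
$\beta_1\geq 2$ is large, $\z\times\z$ or the Klein bottle group. The LERF
hypothesis cannot just be deleted, because Corollary 4.6 of that paper gives
a non-abelian 1-relator group with $\beta_1=2$ whose finite images are all
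abelian. The first part of Question 19 in \cite{but} asks whether it can be
deleted once $\beta_1\geq 3$, and the case $k=1$ of Question 15 asks whether
any lower bound on $\beta_1$ would do.

Progress since then has come from cubulation. The theorems of Hagen and Wise
\cite{hw} and Agol \cite{ag} led to the largeness of $F_n\rtimes\z$ for all
$n\geq 2$ in \cite{butf}, which together with \cite{but} Theorem 3.1
completes the LERF case. The recent preprint \cite{oa2} shows that 1-relator
groups and ascending HNN extensions of finitely generated free groups are
virtually special if they are word hyperbolic, so the non-elementary ones
are large. These results all require the group to have some structure beyond
its deficiency, whereas an arbitrary deficiency 1 group can contain any
given finitely presented group.

Here we need no such structure. Our main result, Theorem \ref{main}, is that
\emph{a finitely presented group $G$ with $\beta_1(G)\geq 3$ and
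$\beta_2(G)<\beta_1(G)$ is large}, where $\beta_i(G)=\dim H_i(G;\q)$. The
groups $\z^2$ and $\z^3$ show that neither inequality can be relaxed. The
second inequality is automatic in deficiency 1, so we obtain in Corollary
\ref{def} that \emph{a deficiency 1 group is large if and only if it has a
finite index subgroup with $\beta_1\geq 3$}. This answers both of the
questions above, with the optimal bound.

The proof ends in the same way as that of \cite{but} Theorem 3.1, with
Lubotzky's observation \cite{lub} that an HNN extension is large if an
associated subgroup can be separated from the base in a finite quotient. Our
task is to find a quotient of $G$ in which this separability can be proved.
Supposing that $G$ is not large, we choose in Section 2 a homomorphism
$\chi:G\to\z$ and a prime $p$ such that the image $N$ of $\ker\chi$ in the
pro-$p$ completion of $G$ lies in a free pro-$p$ group, and such that no
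element outside $\ker\chi$ conjugates a non-trivial finitely generated
subgroup of $N$ into itself. This is where $\beta_1\geq 3$ is used. In
Section 3 we see that finitely generated subgroups of $N$ are hyperbolic,
locally quasiconvex and virtually special, and we bound their intersections.
This depends on work of Kielak \cite{ki}, of Linton \cite{lin1,lin2}, and of
Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta \cite{jks}. Section 4 deals
with descending chains of such subgroups. In Section 5 we map $G$ onto an HNN
extension of a subgroup of $N$ and show that it has finite stature, so that a
separability theorem of Huang and Wise \cite{huw} applies.

We do not settle the case of virtual first Betti number 1 or 2, even for
residually finite groups. Section 6 records what remains.

\section{Affine representations and pro-$p$ completions}

From now until Theorem \ref{main}, $G$ is a finitely presented group with
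$b=\beta_1(G)\geq 3$ and $\beta_2(G)<b$ which is \emph{not} large. We count
the trivial group as cyclic, and we write $I_S$ for the augmentation ideal
of $\q S$.

We begin by choosing $\chi$. The use of valuations to obstruct ascending HNN
extensions goes back to Bieri and Strebel \cite{bs}. The point here is that
when $b\geq 3$ we can obstruct $\chi$ and $-\chi$ at the same time.

\begin{lem}\label{aff}
There are a surjection $\chi:G\to\z$ with kernel $K$, an integral domain $R$
and an action $\rho$ of $G$ on $R$ by affine maps
$\rho(g):z\mapsto\theta(g)z+d(g)$ such that:\\
(i) $\rho(K)$ is not virtually abelian;\\
(ii) the subring $R_0$ generated by $\theta(K)$ is Noetherian, and
$\theta(g)$ is not integral over $R_0$ if $\chi(g)\neq 0$;\\
(iii) $\rho(G)$ is residually a finite $p$-group for every prime $p$.
\end{lem}
\begin{proof}
Let $\z^b$, with basis $x_1,\ldots,x_b$, be the free abelianisation of $G$.
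Let $\Lambda$ be the localisation of $\q[\z^b]$ at its augmentation ideal,
with maximal ideal $\mathfrak a$, and put $M=\Lambda\otimes_{\q G}I_G$. If
$g_j\in G$ maps to $x_j$ then the $g_j-1$ form a minimal generating set for
$M$ by Nakayama's lemma. The number of relations needed is the dimension of
${\rm Tor}_1^\Lambda(\q,M)$, which is a quotient of
${\rm Tor}_1^{\q G}(\q,I_G)=H_2(G;\q)$. Thus $M$ has a presentation matrix
with $b-1$ rows, $b$ columns and entries in $\mathfrak a$. Every row is
orthogonal to $(x_1-1,\ldots,x_b-1)$, whose entries are coprime in the
unique factorisation domain $\Lambda$. Hence the maximal minors are
$\pm(x_j-1)\Delta$ for some $\Delta\in\Lambda$. They lie in
$\mathfrak a^{b-1}\subseteq\mathfrak a^2$, so $\Delta\in\mathfrak a$. We may
therefore take an irreducible $f\in\z[\z^b]$ which divides $\Delta$ in
$\Lambda$ and has $f(1,\ldots,1)=0$.

Let $R=\z[\z^b]/(f)$, a domain of characteristic zero with field of
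fractions $E$, and let $\theta:G\to\z^b\to R^\times$ be the natural map. As
$f$ cannot divide both $u-1$ and $v-1$ for independent $u,v\in\z^b$, every
rank 2 subgroup of $\z^b$ has infinite image in $R^\times$. Our matrix has
rank at most $b-2$ over $E$, so the space ${\rm Hom}_\Lambda(M,E)$ of
derivations $G\to E$ has dimension at least 2. Those which factor through
$\z^b$ are inner, because $\theta$ is non-trivial, and so form a line. Take
a derivation $d$ outside this line and clear denominators so that
$d(G)\subseteq R$. This defines $\rho$. The ideal
$\mathfrak m=(p,x_1-1,\ldots,x_b-1)$ of $R$ is proper, its powers intersect
trivially by Krull's theorem, and $G$ acts on each $R/\mathfrak m^i$ as a
finite $p$-group. This gives (iii).

The equations $f(x_1,\ldots,x_b)=f(x_1^{-1},\ldots,x_b^{-1})=0$ have the
solution $(1,\ldots,1)$ in $(\mathbb C^\times)^b$. Their solution set
therefore has dimension at least $b-2\geq 1$ and contains an irreducible
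curve. Some $x_j$ has a zero on the smooth projective model of this curve,
and the order of vanishing at that point is a non-zero homomorphism
$\z^b\to\z$. Divide it by a positive integer to get a surjection $\chi$. By
the first equation, the minimum of $\chi$ over the monomials of $f$ is
attained at least twice. By the second, so is the maximum. The same is then
true of every non-zero multiple of $f$. An integral equation for $\theta(g)$
over $R_0$, with $\chi(g)\neq 0$, would give a multiple of $f$ in which one
of these extremes is attained only once. As $R_0$ is a finitely generated
ring, (ii) follows.

Finally $\rho(K)$ contains a non-trivial translation by the choice of $d$,
and $\theta(K)$ contains an element of infinite order since $b-1\geq 2$.
This gives (i).
\end{proof}

Howie's criterion (\cite{how} Theorem A) states that a finitely presented
group is large if it maps onto $\z$ with a kernel whose first homology over
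$\q$ or $\fp$ is infinite dimensional. Fix $t\in G$ with $\chi(t)=1$. By the
criterion, the finitely generated $\z[t^{\pm1}]$-module $K/K'$ is killed by
a polynomial $(t-1)^kq(t)$ with $q(1)\neq 0$. Choose a prime $p$ dividing
neither $q(1)$ nor the orders of the torsion subgroups of $H_1(G;\z)$ and
$H_2(G;\z)$.

Let $P$ be the pro-$p$ completion of $G$, and let $\Gamma$ and $N$ be the
images of $G$ and $K$ in $P$. We write $\overline S$ for the closure of a
subgroup $S$ of $P$ and put $F=\overline N$, which is the kernel of the
extension $\chi:P\to\z_p$. By Lemma \ref{aff} (iii), $\rho$ factors through
$\Gamma$ and extends to a continuous map from $P$ to a pro-$p$ group. In
particular $F$ is not virtually abelian.

We use the following facts about free pro-$p$ groups, for which see
\cite{rz}. Their closed subgroups are free and their lower central factors
are torsion free. A finitely generated closed subgroup is a free factor of
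an open subgroup, and if it is non-trivial and normal then it is itself
open. It follows that the centraliser of a non-trivial element is a
self-normalising copy of $\z_p$, which is also the centraliser of each of
its non-trivial elements.

The next lemma rests on an observation about pro-$p$ groups of positive
deficiency which can be found in \cite{hs}.

\begin{lem}\label{free}
Let $P_1$ be open in $P$, so that it is the pro-$p$ completion of its
preimage $G_1$ in $G$. For any surjection $\phi:G_1\to\z$, the kernel of the
induced map $P_1\to\z_p$ is a finitely generated free pro-$p$ group. In
particular this is true of $F$.
\end{lem}
\begin{proof}
We have $\dim H^1(P;\fp)=b$ and $\dim H^2(P;\fp)\leq\dim H^2(G;\fp)<b$. So
$P$ has a pro-$p$ presentation of positive deficiency, and hence so does
$P_1$, say with $m$ generators and $r<m$ relators. The kernel $F_1$ in
question is the closure of the image of $\ker\phi$, so $H_1(F_1;\fp)$ is
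finite by Howie's criterion and $F_1$ is finitely generated. The presentation
gives a complex $\Omega^r\to\Omega^m\to\Omega$ over the domain
$\Omega=\fp[[\z_p]]$, whose middle homology is $H_1(F_1;\fp)$ and whose left
hand kernel maps onto $H_2(F_1;\fp)$. The first map must have rank
$m-1\geq r$, so it is injective. Thus $H_2(F_1;\fp)=0$ and $F_1$ is free.
\end{proof}

\begin{lem}\label{noz2}
The group $N$ does not contain $\z\times\z$.
\end{lem}
\begin{proof}
As $p\nmid q(1)$, the element $q(t)$ acts invertibly on the abelianisation
of $F$, so $t$ acts unipotently. Hence $P/\gamma_cF$ is nilpotent for every
term $\gamma_cF$ of the lower central series. It is the pro-$p$ completion of
$G/\gamma_cK$, and so also of the image $G_c$ of $G$ in $P/\gamma_cF$. A copy
of $\z\times\z$ in $N$ has closure $\z_p$, so it embeds in $G_c$ for large
$c$. But a finitely generated nilpotent group induces the full pro-$p$
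topology on each of its subgroups, so its closure in $P/\gamma_cF$ would be
$\z_p\times\z_p$.
\end{proof}

We now give a pro-$p$ counterpart of the argument for reducible
automorphisms in \cite{but} Theorem 2.1.

\begin{lem}\label{open}
Let $J\neq 1$ be a finitely generated subgroup of $N$. If $\overline J$ is
normalised by some $g\in\Gamma$ with $\chi(g)\neq 0$ then $\overline J$ is
open in $F$.
\end{lem}
\begin{proof}
Suppose not. For a finitely generated pro-$p$ group $U$ put
$V(U)=U^{\rm ab}\otimes_{\z_p}\q_p$. It is enough to find an open subgroup
$P_1$ containing $J$ and some $g^m$, $m\geq 1$, such that these do not span
$V(P_1)=H_1(G_1;\q)\otimes\q_p$. Indeed their span is defined over $\q$, so
there is then a surjection $G_1\to\z$ whose extension to $P_1$ kills $J$ and
$g^m$. By Lemma \ref{free} the group
$\overline{\langle J,g^m\rangle}=\overline J\rtimes\z_p$ is free, which is
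impossible as $\overline J$ is not open in it.

If $J$ maps to zero in $V(P)$ then $P_1=P$ will do. Otherwise $g$ has the
eigenvalue 1 on $V(\overline J)$. Now $\overline J$ is a proper free factor
of an open subgroup of $F$. Map this subgroup onto a cyclic $p$-group of
order $k>\dim V(\overline J)$, killing $\overline J$, and let $U$ be the
kernel. By Schreier's method there are $y_1,\ldots,y_k\in F$ such that the
groups $y_i\overline Jy_i^{-1}$ lie in $U$ and the direct sum of the
$V(y_i\overline Jy_i^{-1})$ embeds in $V(U)$.

Take an open characteristic subgroup $U_0\leq U$ of $F$ and a power $g^m$
acting trivially on $F/U_0$. Then $g^m$ normalises $U$ and
$g^my_ig^{-m}\in Uy_i$, so $g^m$ acts on each of the $k$ summands as it does
on $V(\overline J)$. Its fixed space in $V(U)$, and hence its space of
coinvariants, has dimension at least $k$. For the open subgroup
$P_1=U\rtimes\overline{\langle g^m\rangle}$ we get $\dim V(P_1)\geq k+1$,
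whereas $J$ and $g^m$ span at most $k$ dimensions.
\end{proof}

\begin{co}\label{noasc}
Let $g\in\Gamma$.\\
(i) If $J\neq 1$ is a finitely generated subgroup of $N$ and
$gJg^{-1}\leq J$ then $\chi(g)=0$.\\
(ii) If $1\neq x\in N$ and $g$ conjugates a non-trivial power of $x$ to a
power of $x$, then $g$ commutes with every element of $N$ which has a
non-trivial power in $\langle x\rangle$.
\end{co}
\begin{proof}
(i) Suppose $\chi(g)\neq 0$. A closed subgroup of a profinite group is not
conjugate to a proper subgroup of itself, so $g$ normalises $\overline J$,
which is therefore open in $F$. By Lemma \ref{aff} (i), $\rho(J)$ is not
abelian, so it contains non-trivial translations. Let $W\subseteq R$ be the
$R_0$-module spanned by the translations in $\rho(J)$. It lies in the module
spanned by the values of $d$ on generators of $J$, so it is finitely
generated. As $W\neq 0$ and $\theta(g)W\subseteq W$, the element $\theta(g)$
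is integral over $R_0$, contrary to Lemma \ref{aff} (ii).

(ii) The centraliser $Z\cong\z_p$ of $x$ in $F$ contains all the elements in
question. It is normalised by $g$, and hence so is its closed subgroup
$\overline{\langle x\rangle}$. Since $F$ is not virtually abelian, Lemma
\ref{open} gives $\chi(g)=0$. Thus $g\in F$, and so $g\in Z$.
\end{proof}

\section{Finitely generated subgroups of the kernel}

In this section we use only that $N$ is a subgroup of a free pro-$p$ group
and does not contain $\z\times\z$. We write $\bt(S)$ for the first
$L^2$-Betti number of $S$. This is multiplicative on passing to finite index
subgroups, is at most the number of generators, and satisfies
$\bt(S*T)=\bt(S)+\bt(T)+1$ for infinite $S$ and $T$.

By a mapping torus we mean an ascending HNN extension of a non-trivial
finitely generated group, semidirect products with $\z$ included. It has
$\bt=0$, because its finite cyclic covers need only boundedly many
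generators. In a free-by-cyclic group we allow the free kernel to have
infinite rank. A finitely generated free-by-cyclic group has a finite
2-dimensional classifying space by \cite{fh}, and its second $L^2$-Betti
number vanishes. So an infinite finitely generated virtually free-by-cyclic
group $S$ has Euler characteristic $-\bt(S)$.

Recall that $S$ is RFRS if it has a chain $S=S_0\geq S_1\geq\cdots$ of finite
index normal subgroups with trivial intersection, such that each
$S_i\to S_i/S_{i+1}$ factors through a torsion free abelian group.

\begin{lem}\label{pos}
A non-trivial finitely generated subgroup $S$ of $N$ is RFRS and maps onto
$\z$. If it is not cyclic then $\bt(S)>0$. In particular $N$ is locally
indicable and contains no mapping torus.
\end{lem}
\begin{proof}
Let $\Phi_i$ be the Frattini series of $\overline S$ and put
$S_i=S\cap\Phi_i$. Each $\Phi_i$ is free, so has torsion free
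abelianisation, which proves the first sentence. If $S$ is not cyclic then
$\overline S$ has rank at least 2 by Lemma \ref{noz2}. Schreier's formula
then gives $\beta_1(S_i)\geq{\rm rank}\,\Phi_i>[S:S_i]$, and
$\bt(S)\geq\limsup\beta_1(S_i)/[S:S_i]$ by \cite{lo}.
\end{proof}

If $S$ is locally indicable then by \cite{jl} the division closure $\D(S)$ of
$\q S$ in the algebra of affiliated operators is a division ring, and $\bt(S)$
is the dimension of $H_1(S;\D(S))$. For $L\leq S$ we have
$\D(L)\subseteq\D(S)$, and representatives of distinct cosets $Lg$ are left
linearly independent over $\D(L)$.

We call $Y\subseteq S$ an $L^2$-basis if the elements $y-1$ form a basis of
$\D(S)\otimes_{\q S}I_S$. A derivation from $S$ to a $\D(S)$-vector space can
then be prescribed freely on $Y$ and is determined by its values there. A
subgroup $A\leq H$ is $L^2$-independent if
$\D(H)\otimes_{\q A}I_A\to\D(H)\otimes_{\q H}I_H$ is injective, in which case
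an $L^2$-basis of $A$ extends to one of $H$.

We need Kielak's theorem (\cite{ki} Theorem 5.2, applied to a presentation of
a module). Let $H$ be a non-trivial finitely generated RFRS group and $M$ a
finitely generated $\q H$-module with $\D(H)\otimes M=0$. Then there are a
finite index subgroup $H_0$ and a surjection $\psi:H_0\to\z$ such that $M$
vanishes on tensoring over $\q H_0$ with the Novikov ring of $\psi$, and also
with that of $-\psi$. The Novikov ring of $\psi$ consists of the formal
rational combinations of elements of $H_0$ with finitely many terms below any
given value of $\psi$.

\begin{lem}\label{nov}
Let $A\leq H$ be finitely generated subgroups of $N$, with $H\neq 1$ and $A$
$L^2$-independent in $H$. Let $D$ be the amalgam of $k\geq 1$ copies of $H$
along $A$, and let $\kappa:D\to H$ be the identity on each copy. Then there
is a surjection $\psi$ from a finite index subgroup $H_0$ of $H$ to $\z$ such
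that $L=\ker\psi\kappa$ satisfies one of the following. Either $L$ is free,
or it has a finitely generated, non-cyclic, freely indecomposable free
factor which is normalised by an element $s\in\kappa^{-1}(H_0)$ with
$\psi\kappa(s)\neq 0$.
\end{lem}
\begin{proof}
Take finite sets $Y_A\subseteq Y\subseteq X$, where $Y_A$ and $Y$ are
$L^2$-bases of $A$ and $H$, and $X$ generates $H$. In the Cayley graph of $H$,
call an edge red if its label is in $Y$ and blue otherwise. Let $M$ be the
module of rational 1-chains modulo cycles and red edges. This is the quotient
of $I_H$ by the elements $y-1$ for $y\in Y$, so $\D(H)\otimes M=0$. Take $H_0$
and $\psi$ from Kielak's theorem, and give the blue edges integer heights so
that $h\in H_0$ raises heights by $\psi(h)$.

Modulo red edges, a blue edge $e$ is a combination of finitely many cycles
with coefficients in the Novikov ring. Truncating these coefficients gives a
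finite cycle whose blue part is $e$ plus a combination of higher edges. So the
ends of $e$ are joined by a path whose blue edges are all higher than $e$,
and likewise by one whose blue edges are all lower. As there are finitely
many $H_0$-orbits of edges, we may suppose that the heights on these paths
differ from that of $e$ by at most a constant $c$.

Now take the Cayley graph of $D$ with respect to the $k$ copies of $X$, in
which the copies of $Y_A$ are identified, and pull back colours and heights
by $\kappa$. The paths above lift to it. By induction on the absolute value
of the height, the subgraph $\Theta$ made of all red edges and the blue edges
with height in $[-c,c]$ is connected. The group $L$ acts freely on $\Theta$
with finitely many orbits of blue edges.

The kernel of $\kappa$ is free, so $D$ is locally indicable. Let $V$ be the
left $\D(D)$-vector space with one basis vector for each red generator. Each
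copy of $H$ has a derivation to $V$ sending its red generators to the
corresponding vectors. These agree on $Y_A$, hence on $A$, so they define a
derivation $\delta:D\to V$. Give the edge from $g$ to $gx$ the value
$g\delta(x)$, so that values sum to zero around any circuit. The values of
representatives for the $L$-orbits of red edges are independent over $\D(L)$,
while the blue edges of $\Theta$ span a finite dimensional $\D(L)$-space. So
we can set aside finitely many orbits of edges of $\Theta$, including all the
blue ones, in such a way that representatives of the remaining orbits are
independent modulo the span of those set aside.

It follows that no embedded circuit in $\Theta$ uses a remaining edge.
Collapsing the edges set aside therefore gives a tree. On this tree $L$ acts
with trivial edge stabilisers and with finitely generated vertex stabilisers,
which are trivial outside finitely many orbits. By Grushko's theorem, $L$ is
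the free product of a free group and finitely many finitely generated,
non-cyclic, freely indecomposable groups. By Kurosh's theorem the
$L$-conjugacy classes of the latter are permuted by $\kappa^{-1}(H_0)$, and
the result follows.
\end{proof}

The case $k=1$ gives the next statement, for which we claim no novelty. A
result of this kind for subgroups of the pronilpotent completion of a free
group is proved in \cite{pn}, also by way of Linton's criterion. See
\cite{kl} for an earlier use of Novikov rings to produce free kernels.

\begin{co}\label{nice}
Every finitely generated subgroup $H$ of $N$ is virtually free-by-cyclic,
word hyperbolic, locally quasiconvex and virtually compact special.
\end{co}
\begin{proof}
We may assume $H\neq 1$.Apply Lemma \ref{nov} with $A=H$ and $k=1$. The second alternative would give
a mapping torus in $N$, so $H_0$ is free-by-cyclic. Linton shows in
\cite{lin1} Corollary 1.2 that a finitely generated free-by-cyclic group
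containing no mapping torus is hyperbolic and locally quasiconvex, and in
\cite{lin2} Corollary 1.5 that a hyperbolic free-by-cyclic group is virtually
compact special. These properties pass from $H_0$ to $H$.
\end{proof}

We can thus apply the standard properties of quasiconvex subgroups (see
\cite{gmrs}) to any finitely generated $S,A\leq H$. The intersection
$S\cap A$ is finitely generated. Only finitely many double cosets $ShA$ have
$S\cap hAh^{-1}\neq 1$. Also $A$ has finite height, meaning that there is a
bound on the number of cosets $hA$ fixed by a non-trivial element of $H$.

A finitely generated subgroup $A\leq H$ is $L^2$-compressed if
$\bt(A)\leq\bt(A_1)$ for every finitely generated $A_1$ with
$A\leq A_1\leq H$. By \cite{jks} Theorem 1.4, if $H$ is finitely generated,
torsion free and virtually free-by-cyclic then its $L^2$-compressed subgroups
are $L^2$-independent. For free groups the following is due to Antol\'in and
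Jaikin-Zapirain \cite{aj} and Jaikin-Zapirain \cite{jz}.

\begin{thm}\label{inert}
Let $H\leq N$ be finitely generated and let $A$ be $L^2$-compressed in $H$.
Then for every finitely generated $S\leq H$ we have
\[\sum_{ShA\in S\backslash H/A}\bt(S\cap hAh^{-1})\leq\bt(S).\]
\end{thm}
\begin{proof}
As $A$ is $L^2$-independent, Lemma \ref{nov} applies for every $k$. Regard
$D$ as a star of groups, with $A$ at the centre and on the edges, and with $H$
at each of the $k$ leaves. Then $\kappa$ is injective on the stabilisers in
the Bass--Serre tree. For $S\leq H$, the induced splitting of $\kappa^{-1}(S)$
is over a complete bipartite graph. On one side are $k$ vertices with group
$S$. On the other is one vertex for each double coset $ShA$, and this vertex
and its edges have group $S_h=S\cap hAh^{-1}$.

We claim that $D$ is virtually free-by-cyclic. If not, let $J$ be the free
factor of $L$ normalised by $s$ in Lemma \ref{nov}. If $J$ fixes a vertex then
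$\kappa(J)\rtimes\langle\kappa(s)\rangle$ is a mapping torus in $H$, which is
impossible. So $J$ has a unique minimal subtree, which has finitely many
$J$-orbits of edges and is preserved by $s$. Since $J$ is freely
indecomposable and not cyclic, this subtree has an edge $e$ with $J_e\neq 1$.
The stabiliser of $e$ in $\kappa^{-1}\kappa(J)\leq L$ is isomorphic to some
$\kappa(J)\cap hAh^{-1}$, so it is finitely generated. By Kurosh's theorem it
has $J_e$ as a free factor, so $J_e$ is finitely generated too. Some element
of $Js^m$ with $m\geq 1$ fixes $e$ and hence normalises $J_e$. This again
gives a mapping torus in $H$, proving the claim.

Now let $S\neq 1$ be finitely generated. We may assume that some $S_h$ is
non-trivial. In the splitting of $\kappa^{-1}(S)$, delete the vertices with
$S_h=1$. What is left is a finite connected graph of groups whose fundamental
group is a finitely generated infinite subgroup of $D$. By the claim its Euler
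characteristic is at most zero, that is,
\[-k\,\bt(S)+(k-1)\sum\bt(S_h)\leq 0.\]
Now let $k$ tend to infinity.
\end{proof}

\section{Descending chains of subgroups}

Theorem \ref{inert} will provide chains of subgroups on which $\bt$ is
bounded. We first convert this into a bound on the number of generators. The
statement is closely related to the negative immersions property studied by
Abdenbi and Wise in \cite{aw}.

\begin{lem}\label{rank}
Let $H\leq N$ be finitely generated and let $h\geq 0$. There is $r$ such that
every finitely generated $S\leq H$ with $\bt(S)\leq h$ is generated by $r$
elements.
\end{lem}
\begin{proof}
On passing to a finite index subgroup we may assume that $H$ is
free-by-cyclic. By Grushko's theorem and the formula for $\bt$ of a free
product, we may also assume that $S$ is freely indecomposable and not cyclic.
By \cite{fh} we can write $H$ as an HNN extension of a finitely generated free
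group $V$ in which one of the associated subgroups, say $E$, is a free factor
of $V$. Fix a basis of $V$ extending one of $E$.

A vertex $v$ of the Bass--Serre tree is a coset of $V$, which we view as a copy
of the Cayley tree of $V$. The outgoing edges $e$ at $v$ are the cosets of $E$
inside it, and these span disjoint subtrees. The vertices and edges with
non-trivial stabiliser in $S$ form a subtree, since $S$ is freely
indecomposable and not cyclic. This has finitely many $S$-orbits and gives a
splitting of $S$. For such $v$ and $e$, let $\Lambda_v$ and
$\Lambda_e\subseteq\Lambda_v$ be the minimal subtrees of $S_v$ and $S_e$ in the
Cayley tree. The quotients by $S$ of their disjoint unions are finite graphs
$\Theta\supseteq\Theta'$ with no vertex of valence less than 2, and $\bt(S)$ is
the Euler characteristic of $\Theta'$ minus that of $\Theta$.

A branch point is a vertex of valence at least 3. Call a vertex of $\Theta$, or
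a lift of it, bad if it is a branch point outside $\Theta'$, or if it lies in
$\Theta'$ and meets an edge outside $\Theta'$. Summing valences shows that
$\Theta$ has at most $2h$ bad vertices.

We claim that every branch point $x$ of every $\Lambda_v$ lies within a distance
of a bad vertex which depends only on $H$. Choose $n$ so that no non-trivial
element of $H$ fixes a segment of length $n$ in the Bass--Serre tree. If $e$ goes
from $v$ to $v'$ then right multiplication by the stable letter or its inverse
embeds the coset $e$ quasi-isometrically in the coset $v'$. So there is $c$,
depending only on $H$, such that $\Lambda_e$ lies within $c$ of $\Lambda_{v'}$
and each branch point of $\Lambda_e$ lies within $c$ of a branch point of
$\Lambda_{v'}$.

Take a reduced path $\gamma$ of length $l$ in $\Lambda_v$ starting at $x$. If
$\gamma$ has no bad vertex then it lies in some $\Lambda_e$ having $x$ as a branch
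point. It is then within $c$ of a subtree of $\Lambda_{v'}$ which contains a branch
point and whose diameter is bounded in terms of $l$ and $H$. If there is no bad
vertex in a sufficiently big ball about $x$, we can repeat this $n$ times. We
obtain a segment $v=v_0,\ldots,v_n$ such that every vertex of $\gamma$ is within
$nc$ of each coset $v_i$. When $l$ is large in terms of $n$, $c$ and $H$, there are
distinct vertices $y,z$ of $\gamma$ and elements $w_i$ with $yw_i,zw_i\in v_i$ for
all $i$. Then $zy^{-1}$ fixes the segment. This contradiction proves the claim.

Thus $\Theta$ has boundedly many branch points, so the ranks of the non-cyclic
vertex groups of $S$ have sum at most some $m$ depending only on $H$ and $h$. At
most $m$ edges leave these vertices, as they correspond to disjoint subgraphs with
non-trivial fundamental group. A vertex with cyclic group is either a sink, or has
just one outgoing edge, and this edge carries the whole vertex group. By
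connectedness there are at most $m+1$ sinks and at most $m+1$ edges outside a
maximal tree. The cyclic vertex groups which are not at sinks are redundant in a
generating set, because by the choice of $n$ the outgoing edges lead from them to a
sink or to a non-cyclic vertex group. Hence $3m+2$ generators suffice.
\end{proof}

For the next lemma we use shortest labelled graphs, in the spirit of the Nielsen
methods of Kapovich and Weidmann \cite{kw}.

\begin{lem}\label{chain}
Let $H$ be torsion free, word hyperbolic and locally quasiconvex, and let
$S_1\geq S_2\geq\cdots$ be subgroups each generated by $r$ elements.\\
(i) There are finitely generated subgroups $R_1,\ldots,R_k$, each conjugate into
every $S_n$, such that any finitely generated subgroup which is conjugate into
every $S_n$ is conjugate into some $R_i$.\\
(ii) Suppose that for each $x\neq 1$ there is an $n$ such that no non-trivial power
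of $x$ is conjugate into $S_n$. Let $E\leq H$ be finitely generated, with
$E\cap gEg^{-1}$ cyclic for all $g\notin E$. Then $S_n\cap E$ is a free factor of
$S_n$ for infinitely many $n$.
\end{lem}
\begin{proof}
We are free to pass to subsequences. Consider finite connected graphs with first
Betti number at most $r$, with edges labelled by generators of $H$, whose loops at
a vertex read a conjugate of $S_n$. Let $\Theta_n$ be one with the fewest edges. It
has no vertex of valence 1, so it is a union of at most $3r$ arcs meeting only at
their ends. On a subsequence these arcs are arranged in a fixed pattern, and each
has either a constant label or a length tending to infinity. We call the latter arcs
long. The other arcs, together with all ends of arcs, form a fixed graph $\Theta$.
Let $R_1,\ldots,R_k$ be the subgroups read by loops in its components.

For a path $w$, let $|w|$ be the length in $H$ of the element it reads. Suppose that
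$w$ is a terminal segment of an oriented long arc $\alpha$ and that $u$ is a path in
$\Theta$ starting at the end of $\alpha$. We could reattach $w$ at the end of $u$ and
label it by a shortest word for $wu$, without changing the subgroup. So by minimality
$\alpha$ is geodesic and
\begin{equation}\label{near}
|wu|\geq|w|.
\end{equation}
The elements read by such paths $u$ form a quasiconvex set, as the $R_i$ are
quasiconvex. By (\ref{near}) the end of $\alpha$ is a nearest point of this set to
the start of $\alpha$. Hence $|\alpha u|\geq|\alpha|+|u|-C_0$, with $C_0$ independent
of $n$.

Call a path $\alpha u\beta$, with $\alpha,\beta$ long arcs and $u$ in $\Theta$, reduced
unless $\beta=\alpha^{-1}$ and $|u|=0$. We claim that there is $C$ such that, for all
large $n$ and all reduced $\alpha u\beta$,
\begin{equation}\label{triple}
|\alpha u\beta|\geq|\alpha|+|u|+|\beta|-C.
\end{equation}
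If $|u|$ exceeds a suitable constant $l$, this follows from the previous paragraph by
hyperbolicity. Suppose that the claim fails for $|u|\leq l$. Then there is a constant
$l'$ with the following property. For any $j$ there are arbitrarily large $n$ and
reduced paths $\alpha u\beta$ with $|u|\leq l$ such that the terminal segment $w$ of
$\alpha$ and the initial segment $w'$ of $\beta$ of length $j$ have $|wuw'|\leq l'$.

If $\beta\neq\alpha^{-1}$ then $w$ and $w'$ share no edge once $n$ is large. We can then
delete $w'$ and join the start of $w$ to the end of $w'$ by a shortest word for $wuw'$,
which contradicts minimality if $j>l'$. If $\beta=\alpha^{-1}$ then $u$ is a loop reading
one of finitely many non-trivial elements, and $|wuw^{-1}|\leq l'$. As $\langle u\rangle$
has finite index in its centraliser, $w$ lies in one of finitely many cosets of
$\langle u\rangle$. So some $|wu^i|$ is bounded independently of $j$, which contradicts
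(\ref{near}). This proves (\ref{triple}).

Consider a path $\cdots\alpha_1u_1\alpha_2u_2\cdots$ in which every
$\alpha_iu_i\alpha_{i+1}$ is reduced, and replace each $u_i$ by a geodesic. By
(\ref{triple}) this is a local $(1,C)$-quasigeodesic on a scale tending to infinity with
$n$. So for large $n$ it is a quasigeodesic with constants independent of $n$. It follows
that $S_n$ is the fundamental group of a graph of groups with the $R_i$ as vertex groups,
the long arcs as edges, and trivial edge groups. Let $T_n$ be the Bass--Serre tree, whose
edges we realise equivariantly as long geodesics in the Cayley graph of $H$. The edges
on the axis of a hyperbolic element of $S_n$ lie on a uniform quasigeodesic joining its
fixed points in $\partial H$. Moreover the translation lengths in $H$ of such elements
tend to infinity with $n$.

If a fixed finitely generated subgroup is conjugated into $S_n$ for large $n$, then its
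generators and their pairwise products must be elliptic in $T_n$. So it fixes a vertex,
which proves (i).

In (ii) the $R_i$ are trivial, so $S_n$ acts freely on $T_n$. Suppose that for all large
$n$ the group $S_n\cap E$ is not a free factor, and let $T_n'$ be its minimal subtree.
Then $(S_n\cap E)\backslash T_n'\to S_n\backslash T_n$ is not injective on edges. So some
edge $\alpha_n$ lies in $T_n'\cap g_nT_n'$, where $g_n\in S_n$ is not in $E$. As $E$ is
quasiconvex, $\alpha_n$ is uniformly close to both $E$ and $g_nE$. On a subsequence there
are therefore $h_n\in E$ and a fixed $g\notin E$ such that $h_n\alpha_n$ is uniformly close
to $E$ and $gE$, hence to $E\cap gEg^{-1}=\langle x\rangle$. The lengths of the $\alpha_n$
tend to infinity, so $x\neq 1$.

Now fix $m$. For $n\geq m$ the edge $\alpha_n$ is on the axis of an element of $S_m$, so it
lies within a distance of $S_m$ that is independent of $n$. Thus for large $n$ many powers
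of $x$ lie within a fixed distance of $h_nS_m$. Hence $x^iw,x^jw\in h_nS_m$ for some $w$ and
$i\neq j$, and $x^{i-j}$ is conjugate into $S_m$. As $m$ was arbitrary, this contradicts the
hypothesis.
\end{proof}

\section{An HNN extension of finite stature}

Let $A\leq H$ be finitely generated subgroups of $N$ with $B=tAt^{-1}\leq H$. We can form the
HNN extension
\[G^*=\langle H,s\mid sas^{-1}=tat^{-1}\mbox{ for }a\in A\rangle,\]
where $tat^{-1}$ is evaluated in $N$. There is a homomorphism $\pi:G^*\to\Gamma$ which is the
inclusion on $H$ and sends $s$ to $t$. Call $(H,A)$ admissible if the map $G\to\Gamma$ is the
composition of a surjection $G\to G^*$ with $\pi$.

Admissible pairs exist. Indeed $G$ has a finite presentation on $t$ and elements $a_j\in K$ in
which the relators are words in the $t^ia_jt^{-i}$ for $0\leq i\leq n$, with $n\geq 1$. We let
$H$ be generated by the images of these elements, and $A$ by those with $i<n$.

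Fix an admissible pair for which the integer $\bt(A)$ is least. If $A\leq A_1\leq H$ with $A_1$
finitely generated, then $(\langle H,tA_1t^{-1}\rangle,A_1)$ is admissible, because its HNN
extension is generated by $H$ and $s$ and so is a quotient of $G^*$. Similarly
$(\langle H,t^{-1}B_1t\rangle,t^{-1}B_1t)$ is admissible if $B\leq B_1\leq H$ with $B_1$ finitely
generated. Thus both $A$ and $B$ are $L^2$-compressed in $H$.

Let $T$ be the Bass--Serre tree of $G^*$ and $v_0$ the vertex fixed by $H$. We give the vertex
$gv_0$ the height $\chi\pi(g)$, so that every edge at a vertex points either up or down. We write
$G^*_\sigma$ for the pointwise stabiliser of a subtree $\sigma$. If $\sigma$ is finite then this is
finitely generated, and $\pi$ embeds it in $N$. We have three basic facts.

\medskip\noindent
(1) For each $n$ there are finitely many $H$-orbits of subtrees which contain $v_0$, have at most
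$n$ edges and have non-trivial stabiliser. This follows by induction from the finiteness of double
cosets noted after Corollary \ref{nice}.

\medskip\noindent
(2) Let $S\leq G^*_v$ be finitely generated and let $e$ run over representatives for the
$S$-orbits of edges pointing up from $v$. Then $\sum\bt(S\cap G^*_e)\leq\bt(S)$ by Theorem
\ref{inert}. The same is true for the edges pointing down.

\medskip\noindent
(3) Two distinct edges pointing in the same direction from a vertex have cyclic common stabiliser.
This follows from Lemma \ref{pos} and (2), on taking $S$ to be the stabiliser of one of them.

\begin{lem}\label{root}
There is $m\geq 1$ such that if $x\in G^*$ fixes a vertex then $x^m$ fixes every vertex which is
fixed by a non-trivial power of $x$.
\end{lem}
\begin{proof}
Let $e$ be an edge at $v$ and $Z=\langle z\rangle$ a maximal cyclic subgroup of $G^*_v$. Call the
triple $(v,e,Z)$ ramified if $1\neq Z\cap G^*_e\neq Z$. In that case the common stabiliser of $e$
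and $ze$ is non-trivial, and is cyclic by (3), so it determines $Z$. By (1) there are therefore
finitely many orbits of ramified triples. Let $m$ be the product over these orbits of the indices
$[Z:Z\cap G^*_e]$.

Take a path with vertices $w_0,w_1,\ldots$ and edges $e_1,e_2,\ldots$ which is fixed by a non-trivial
power of $x$, where $x$ fixes $w_0$. Let $Z_i$ and $Z_i'$ be the maximal cyclic subgroups of
$G^*_{w_i}$ and $G^*_{e_i}$ containing this power, so that $Z_i'=Z_{i-1}\cap G^*_{e_i}\leq Z_i$. Let
$m_i$ be the product of the indices over those ramified orbits which occur among the triples
$(w_{j-1},e_j,Z_{j-1})$ for $j\leq i$, with $m_0=1$. We show by induction that $x^{m_i}\in Z_i'$,
which is enough as $m_i$ divides $m$.

We know that $x^{m_{i-1}}\in Z_{i-1}$, so the step is clear if the $i$th triple is unramified or lies
in a new orbit. Otherwise it is the image under some $g$ of the $j$th triple, with $j<i$. Then $g$
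conjugates a non-trivial power of $x$ to a power of $x$, and Corollary \ref{noasc} (ii) gives
$\pi(Z_i')=\pi(gZ_j'g^{-1})=\pi(Z_j')$. This group contains $\pi(x^{m_{i-1}})$, and $\pi$ is injective
on $Z_{i-1}$, so $x^{m_{i-1}}\in Z_i'$.
\end{proof}

The counting at the start of the next proof is modelled on that used for Magnus splittings of
1-relator groups in \cite{lin3} and \cite{oa1}.

\begin{lem}\label{cyc}
All sufficiently long segments in $T$ have cyclic stabiliser.
\end{lem}
\begin{proof}
Call a segment thick if its stabiliser is not cyclic, or equivalently has $\bt>0$. Suppose that there
are thick segments of every length. By (3) the height is monotone along each of them. By (2), the sum of
$\bt(G^*_\sigma)$ over the orbits of thick segments $\sigma$ of length $n$ does not increase with $n$, so
it is eventually constant. From then on equality holds in (2), and every thick segment has a thick
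extension at either end. The number of orbits is then non-decreasing and bounded, so it too becomes
constant. Thus there is $n_0$ such that any thick segment $\sigma$ of length at least $n_0$ has, at each
end, exactly one $G^*_\sigma$-orbit of thick extensions by an edge, and these extensions have the same
value of $\bt$ as $\sigma$.

We can therefore choose finitely many lines $\ldots,v_{-1},v_0,v_1,\ldots$, going upwards and with all
their finite subsegments thick, such that every thick segment of length $n\geq n_0$ going up from $v_0$ is
an $H$-translate of $[v_0,v_n]$ on one of them. Each line gives a descending chain
$S_n=G^*_{[v_0,v_n]}$ in $H$ with $\bt(S_n)\leq\bt(A)$. By Lemma \ref{rank}, we can apply Lemma
\ref{chain} to these chains.

Say that a non-trivial finitely generated subgroup persists upwards from $v$ if it fixes arbitrarily long
thick segments going up from $v$, and define persistence downwards similarly. We claim that some subgroup
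persists from $v_0$ in one of the two directions.

Suppose that none persists upwards. If some $x\neq 1$ in $H$ had, for every $n$, a non-trivial power
conjugate into $S_n$, then $\langle x^m\rangle$ would persist upwards by Lemma \ref{root}. So Lemma
\ref{chain} (ii) applies, and by (3) we may take $E=G^*_{[v_{-1},v_0]}$. For some $n\geq n_0$ the group
$S_n\cap E$ is then a free factor of $S_n$ with the same positive value of $\bt$. This forces $S_n\leq E$,
and the same then holds for all bigger $n$. As there are finitely many lines, every sufficiently long thick
segment has a downward extension with the same stabiliser. Repeating this, we see that $S_n$ persists
downwards from $v_0$ for large $n$. This proves the claim. All our hypotheses are symmetric in the two
directions, so we may assume that some subgroup persists upwards from $v_0$.

Apply Lemma \ref{chain} (i) to each of the chains and let $R_1,\ldots,R_k$ be all the non-trivial subgroups
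obtained. These persist upwards from $v_0$, and any subgroup which does so is conjugate in $H$ into one of
them. In particular $k\geq 1$. Since $A$ and $B$ have finite height in $H$, each $R_i$ fixes only finitely
many edges at $v_0$. So $R_i$ also persists upwards from some neighbour above $v_0$. Translating this
neighbour to $v_0$, we find $g_i\in G^*$ with $\chi\pi(g_i)=-1$ which conjugates $R_i$ into some $R_j$. The
map $i\mapsto j$ has a cycle, giving $gR_ig^{-1}\leq R_i$ for some $i$ and some $g$ with $\chi\pi(g)<0$. On
applying $\pi$ we contradict Corollary \ref{noasc} (i).
\end{proof}

A finite graph of groups has finite stature if each vertex group $V$ contains only finitely many
$V$-conjugacy classes of infinite subgroups $V\cap C$, where $C$ is an intersection of possibly infinitely
many conjugates of vertex groups. Huang and Wise prove the following in \cite{huw} Theorem 1.3. Suppose that
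a finite graph of groups has finite stature, that its vertex groups are word hyperbolic and virtually compact
special, and that its edge groups are quasiconvex in the vertex groups. Then every quasiconvex subgroup of a
vertex group is separable in the fundamental group.

\begin{lem}\label{stat}
The HNN extension $G^*$ has finite stature.
\end{lem}
\begin{proof}
Let $Q\neq 1$ be the pointwise stabiliser of a set of vertices containing $v_0$. Then $Q=G^*_\sigma$, where
$\sigma$ is the subtree fixed by $Q$. Choose $n$ such that segments of length $n$ have cyclic stabiliser. If
$\sigma$ is a segment of length less than $n$ then by (1) there are finitely many possibilities for $Q$ up to
conjugacy in $H$.

Otherwise $\sigma$ contains either a segment of length $n$ through $v_0$, or two edges pointing in the same
direction from a vertex at distance less than $n$ from $v_0$. In both cases $\sigma$ has a subtree which contains
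$v_0$, has at most $n+1$ edges, and has cyclic stabiliser $\langle y\rangle\geq Q$. By (1) there are finitely many
possibilities for $\langle y\rangle$ up to conjugacy in $H$. By Lemma \ref{root} we have $y^m\in Q$, which leaves
finitely many choices for $Q$.
\end{proof}

We can now dispense with our standing assumption.

\begin{thm}\label{main}
If $G$ is finitely presented with $\beta_1(G)\geq 3$ and $\beta_2(G)<\beta_1(G)$ then $G$ is large.
\end{thm}
\begin{proof}
Suppose not, and form the quotient $G^*$ of $G$ as above. We have $H\neq 1$ because $N\neq 1$. Also $A\neq H$,
for otherwise $tHt^{-1}\leq H$, contrary to Corollary \ref{noasc} (i). By Corollary \ref{nice}, Lemma \ref{stat}
and the theorem of Huang and Wise, $A$ is separable in $G^*$. So $G^*$ has a finite quotient in which the image of
$A$ is a proper subgroup of the image of $H$. The image of $B$ has the same order as that of $A$, so it is proper
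too. Hence $G^*$ maps onto an HNN extension of a finite group in which both associated subgroups are proper. Such a
group has a non-abelian free subgroup of finite index, so $G$ is large after all.
\end{proof}

\begin{co}\label{def}
A group with a presentation of deficiency 1 is large if and only if it has a finite index subgroup with first Betti
number at least 3. In particular its virtual first Betti number is 1, 2 or infinite.
\end{co}
\begin{proof}
A large group has infinite virtual first Betti number. Conversely, any finite index subgroup $G_1$ is the fundamental
group of a finite 2-complex $X$ with Euler characteristic 0. So $\beta_2(G_1)\leq\beta_2(X)=\beta_1(G_1)-1$, and Theorem
\ref{main} applies to $G_1$ as soon as $\beta_1(G_1)\geq 3$.
\end{proof}

This applies to every 2-generator 1-relator group, whatever the height of the relator and whether or not the group has
Baumslag--Solitar subgroups. By \cite{but} Corollary 4.6, the number 3 cannot be replaced by 2 even for 1-relator groups
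which are not virtually abelian.

\section{Problem List}

The following questions from \cite{but} are not answered by our results.

\medskip\noindent
{\bf 1.} Is a residually finite group of deficiency 1 with first Betti number 2 either large or $\z\times\z$?\\
{\bf Notes:} Apart from Lemma \ref{aff}, our arguments need only $\beta_1\geq 2$. When $\beta_1=2$ the polynomial $\Delta$
need not vanish at $(1,1)$, and its Newton polygon need not have a pair of parallel sides. We are then unable to exclude a
finitely generated subgroup of $N$ with open closure which is conjugated properly into itself. A subgroup of $H$ behaving
like this in $G^*$ would prevent finite stature.

\medskip\noindent
{\bf 2.} Is a deficiency 1 group large whenever the abelianisation of some finite index subgroup needs at least 3
generators?\\
{\bf Notes:} This is the second part of Question 19 in \cite{but}, and by Corollary 4.2 of that paper it holds for relators
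of height 1. By Corollary \ref{def} it is now equivalent to asking whether such a group has virtual first Betti number at
least 3.

\end{document}
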